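\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\Prob}{\mathsf{Prob}}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\ep}{\epsilon}
\newcommand{\pd}{\partial}
\newcommand{\vs}{\varsigma}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}
\newcommand{\fA}{\mathfrak A}
\newcommand{\sF}{\mathsf F}
\newcommand{\sP}{\mathsf p}
\newcommand{\sQ}{\mathsf q}
\newcommand{\sR}{\mathsf r}
\newcommand{\sS}{\mathsf s}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Cov}{Cov}

\begin{document}
\title{\bf PDEs and complete asymptotic expansions for the extreme eigenvalues of $\beta$-ensembles}
\author{Claude}
\date{Autonomous unpublished manuscript}
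\maketitle

\begin{abstract}
We study $\Prob(n,a,b)$, the probability that $(a,b)$ contains the whole spectrum, for $\beta$-ensembles with arbitrary $\beta>0$. In the Gaussian and Laguerre cases it is a boundary value of a solution of two explicit linear partial differential equations, exact for finite $n$. From these we derive a complete asymptotic expansion at the two soft edges, uniform on the plane. Every term is a differential operator with polynomial coefficients applied to a product of two Tracy--Widom distributions. The expansion extends to all regular one-cut potentials and to eigenvalues of any fixed ranks. In particular, the extreme eigenvalues become independent at the exact rate $n^{-2/3}$, with an explicit constant.
\end{abstract}

\section{Introduction}

Extreme eigenvalues are among the most studied objects of random matrix theory, and their finite-size behaviour matters in statistics and signal detection. In the Gaussian Unitary Ensemble (GUE) the scaled largest eigenvalue converges to the Tracy--Widom law \cite{TW}. Ram\'irez, Rider and Vir\'ag \cite{RRV} constructed the corresponding law $F$ for every $\beta>0$, and it is universal \cite{BFG,BEY}.

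Here we are concerned with both ends of the spectrum at once, that is, with the probability $\Prob(n,a,b)$ that $\lambda_{\min}>a$ and $\lambda_{\max}<b$. For the GUE and its Laguerre analogue, Basor, Chen and Zhang \cite{BCZ} found nonlinear partial differential equations (pdes) for a logarithmic derivative of this probability. They used them to study the asymptotic independence of the two eigenvalues, first proved for the GUE in \cite{BDN}. See \cite{AvM} for earlier pdes, \cite{CL,LCX} for extensions to several jumps, and \cite{HHN} for independence in complex Wishart matrices. The sharpest joint result we know is Bornemann's \cite{B1}: for the GUE, the defect of independence is $-\frac14n^{-2/3}F'(x)F'(y)+O(n^{-4/3})$, locally uniformly.

More is known at a single edge. Johnstone and Ma \cite{JM} obtained the rate $n^{-2/3}$ for Gaussian ensembles with $\beta=1,2$. Bornemann \cite{B2,B3} discovered that the higher corrections are linear forms in the derivatives of $F$, with polynomial coefficients. He proved this through ten orders for $\beta=2$ and conjectured the expansions for $\beta=1,4$. Liu, Mao and Zhang \cite{LMZ} proved that complete expansions exist for $\beta=2$ and regular one-cut polynomial potentials. The recent preprint \cite{B4}, which we know only by title, also concerns unitary ensembles, and we claim no novelty for one-edge statements at $\beta=2$. Corrections to the eigenvalue density for $\beta=1$ and even $\beta$ are studied in \cite{FRS,FT}.

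We treat two edges, all orders and all $\beta>0$.
\begin{itemize}
\item For the Gaussian and Laguerre ensembles we find exact linear pdes (Theorems \ref{th:Gpde} and \ref{th:Lpde}). We deduce complete expansions of $\Prob(n,a,b)$ in powers of $(n+\frac12-\frac1\beta)^{-2/3}$, of the linear form just described (Theorems \ref{th:G} and \ref{th:L}). Their marginals prove the existence and the linear form of the expansions conjectured in \cite{B2,B3} for the $j$th largest eigenvalue at $\beta=1,4$. (We prove smooth dependence on the Laguerre aspect ratio, not the polynomial dependence predicted there.)
\item For every regular one-cut potential we obtain such an expansion in powers of $n^{-1/3}$ (Theorem \ref{th:V}). Let $[A,B]$ be the limiting support, and let $X,Y$ be $-\lambda_{\min},\lambda_{\max}$, centred and divided by their Tracy--Widom scales $\sigma_-,\sigma_+$. Then, uniformly on $\R^2$,
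\begin{equation}\label{indep}
\mathbb P(X<x,Y<y)-\mathbb P(X<x)\,\mathbb P(Y<y)
=-\frac2\beta\,\frac{\sqrt{\sigma_-\sigma_+}}{B-A}\,F'(x)F'(y)+O(n^{-1}).
\end{equation}
\end{itemize}

Our method is to perturb the matrix by rank one, with a separate strength for each edge. The resulting pdes are a finite $n$, two-edge version of the equation of Bloemendal and Vir\'ag \cite{BV}. The link between $\beta$-ensembles and linear equations of quantum Painlev\'e or Garnier type is discussed by Rumanov \cite{Rum}. Away from the critical strengths our pdes can be solved asymptotically. This gives a recurrence in $n$, which we sum. General potentials are then reached by the interpolation and loop equations familiar from \cite{BFG,BG1,Shch}.

Section 2 collects the general lemmas. Sections 3, 4 and 5 treat the Gaussian, the one-cut and the Laguerre ensembles.

\section{Preliminaries}

Fix $\beta>0$ and put $\theta=\beta/2$. The eigenvalues $\lambda_1<\dots<\lambda_n$ have density proportional to $\Delta(\lambda)^\beta\prod_m w(\lambda_m)$, where $\Delta$ is the Vandermonde determinant. We treat all fixed ranks $i,j\in\{1,2,\dots,\infty\}$ together, and set
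\[
\Prob(n,a,b)=\mathbb P(\lambda_i>a,\ \lambda_{n+1-j}<b),\qquad (c_1,c_2)=(a,b).
\]
An infinite rank means that the condition is dropped, and $n$ exceeds the finite ranks. The indices $k,l$ always range over $\{1,2\}$.

Let $\Lambda_1<\Lambda_2<\cdots\to\infty$ be the eigenvalues of the stochastic Airy operator $-\pd_x^2+x+\frac2{\sqrt\beta}b'(x)$ of \cite{RRV}. Let $F_j$ be the distribution function of $-\Lambda_j$, so that $F_1=F$, and put $F_\infty=1$ and $\sF=F_i(x)F_j(y)$. For finite $j$,
\begin{equation}\label{tails}
F_j(-x)+1-F_j(x)\le Ce^{-cx^{3/2}},\qquad x>0 .
\end{equation}
The right tail follows from \cite[Theorem 1.3]{RRV} and $F_j\ge F_1$. For the left tail, the min-max principle with $j$ disjointly supported test functions bounds $\Lambda_j$ by a maximum of $j$ Gaussian variables.

\subsection{An integration by parts identity}

In this subsection $w$ is the Gaussian or Laguerre weight of Section 3 or 5. Let $g_1,\dots,g_n$ be independent of each other and of $\lambda$, with density proportional to $g^{\theta-1}e^{-\theta g}$ on $(0,\infty)$, and put
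\[
U(z)=\sum_m\frac{g_m}{z-\lambda_m}.
\]
For a function $e$, define a vector field $Z[e]$ by
\[
Z[e]\lambda_m=g_me(\lambda_m),\qquad
Z[e]\log g_m=-g_me'(\lambda_m)+2\sum_{m'\ne m}\frac{g_{m'}e(\lambda_{m'})}{\lambda_m-\lambda_{m'}} .
\]
It preserves the measure $\prod d\lambda_m\,d\log g_m$, and
\begin{equation}\label{Z}
\begin{gathered}
Z[e]\log\Big(\Delta^2\prod g_m\Big)=-\sum g_me'(\lambda_m),\\
Z[1]U(z)=U(z)^2,\qquad Z\big[\tfrac1{c-\lambda}\big]U(z)=\frac{(U(c)-U(z))^2}{c-z},\\
Z[1]\sum g_m=0,\qquad Z\big[\tfrac1{c-\lambda}\big]\sum g_m=-U(c)^2 .
\end{gathered}
\end{equation}
In the first line the double sums cancel. The second line follows by comparing principal parts at the $\lambda_m$, and the third by letting $z\to\infty$. We also use the Euler field $Z_0=\sum g_m\pd_{g_m}$.

Let $W(z)$ be one of $U(z)$, $U(z)+g_*-z$ and $U(z)+g_0/z$, where the additional independent variables $g_*\in\R$ and $g_0>0$ are specified later. Write $\Omega$ for the open cone in which the random variables live, and $\Div$ for the divergence with respect to their joint law. The function $W$ decreases between its poles. Let $\zeta_1$ be its inverse on one of the two pole-free intervals adjacent to $\lambda_i$, and define $\zeta_2$ likewise for $\lambda_{n+1-j}$. For $u_k$ in fixed open intervals $J_k$ on which these inverses are defined, set
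\[
G(u;c)=\mathbb P\big(\zeta_1(u_1)>c_1,\ \zeta_2(u_2)<c_2\big),\qquad \pd_k=\pd/\pd u_k .
\]

\begin{lemma}\label{le:pde}
Let $Z_c$ be a vector field on $\Omega$, independent of $\theta$, whose coefficients are polynomials in $c$, the coordinates, and the reciprocals of the differences among $c$ and the poles. Suppose that for all $\theta>0$,
\begin{align*}
Z_cW(z)&=\sR(W(z))+\sS(c)\frac{(W(c)-W(z))^2}{c-z},\\
\Div Z_c&=\theta\big[\sS(c)W'(c)+\sQ(W(c),c)\big]+\sR'(W(c)),
\end{align*}
where $\sQ,\sR,\sS$ are polynomials and $\sQ$ is also polynomial in $1/\theta$. Then, as a distribution on $J_1\times J_2\times\{c_1<c_2\}$,
\begin{equation}\label{pde}
\sS(c_k)\pd_{c_k}G=\sQ(u_k,c_k)\pd_kG-\frac1\theta\sum_l\sP_{kl}\,\pd_k\pd_lG,\qquad k=1,2,
\end{equation}
where $\sP_{kk}=\sR(u_k)$ and $\sP_{kl}=\sR(u_l)+\sS(c_k)\frac{(u_k-u_l)^2}{c_k-c_l}$ for $l\ne k$. This remains true if either condition in $G$ is reversed or dropped.
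\end{lemma}

\begin{proof}
Let $H$ be the indicator with $G=\E H$. Locally, its $l$th factor is either constant or a function of the sign of $W(c_l)-u_l$, and it is constant when $c_l$ is near a pole. Hence
\[
\pd_{c_k}H=-W'(c_k)\pd_kH,\qquad Z_{c_k}\pd_kH=-\sum_l\big(Z_{c_k}W(c_l)\big)\pd_l\pd_kH .
\]
Now $\pd_kH$ is a measure carried by $W(c_k)=u_k$, and $\pd_1\pd_2H$ is a measure carried by both of these equations. In particular $\sR(W(c_k))\pd_k^2H=\pd_k(\sR(u_k)\pd_kH)$. It follows that
\begin{equation}\label{divH}
\Div(\pd_kH\,Z_{c_k})=\theta\big[\sQ(u_k,c_k)\pd_kH-\sS(c_k)\pd_{c_k}H\big]-\sum_l\sP_{kl}\pd_k\pd_lH .
\end{equation}

Integrate in $u$ against a test function $\chi(u,c)$. Then $\pd_kH$ becomes a smooth function on $\Omega$. It vanishes unless $|W(c_k)|\le C$, and it depends on $W(c_l)$ only where $|W(c_l)|\le C$. On the latter set, isolate the pole nearest to $c_l$ in the sum defining $W$. This bounds its reciprocal distance from $c_l$ by a polynomial in the coordinates and the reciprocal distance to $\pd\Omega$. So the tested vector field and its derivatives grow at most polynomially at $\pd\Omega$ and at infinity, with degree independent of $\theta$.

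For large $\theta$ the density vanishes to high order on $\pd\Omega$, and the divergence theorem shows that \eqref{divH} has mean zero. Finally, the right side of \eqref{divH}, tested in both $u$ and $c$, is bounded on $\Omega$. Its integral against the unnormalized density is analytic in $\operatorname{Re}\theta>0$, and therefore vanishes for all $\theta>0$.
\end{proof}

\subsection{Formal series and a connection formula}

Let $|\ep|\asymp n^{-1/3}$. Denote by $\fA$ the algebra of formal series $\cA=\sum_{r\ge0}\ep^rA_r$, where $A_r$ is a differential operator in $x,y$ with polynomial coefficients and of order at most $r$. We call $r$ the degree of the term. Let $\fA_+$ be the ideal defined by $A_0=0$, and let $\cA^{<K}$ be the sum of the terms of degree below $K$.

A test function $\phi$ is \emph{admissible}, with constants $C,C_\alpha$, if it is supported in $|x|,|y|\le C\log n$ and $|\pd^\alpha\phi|\le C_\alpha n^{C+3|\alpha|/10}$ for all $\alpha$. For uniformly bounded $Q_n$ we write
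\[
P_n\simeq\cA Q_n
\]
if, for any such constants, any $M$ and all large $K$, we have $\langle P_n-\cA^{<K}Q_n,\phi\rangle=O(n^{-M})$ uniformly in admissible $\phi$.

Since $\frac13-\frac3{10}=\frac1{30}$, a term of degree $r$ contributes $O(n^{C+1-r/30})$. Adjoints of truncated series preserve admissibility. So these relations can be composed, and they can be inverted when $\cA\in1+\fA_+$. By Taylor's formula, multiplication by a smooth function of $(\ep^2x,\ep^2y,\ep)$ acts as an element of $\fA$. Similarly, an affine substitution $x\mapsto x+O(\ep)+O(\ep)x$ that is smooth in $\ep$ acts as an element of $1+\fA_+$. All series below are independent of the ranks $i,j$.

\begin{lemma}\label{le:uniq}
A differential operator with polynomial coefficients that annihilates all $F_j$, or all $F_i(x)F_j(y)$, is zero. Hence, if $Q_n\to\sF$ weakly and $P_n\simeq\cA Q_n$ for all ranks, then $\cA$ is unique.
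\end{lemma}

\begin{proof}
As $j\to\infty$ we have $1-F_j\to0$ locally uniformly, while $\|1-F_j\|_\infty=1$. So the $F_j$ span a space of infinite dimension. But the bounded solutions of a nonzero linear ordinary differential equation with polynomial coefficients form a space of finite dimension. In two variables, write the operator as $\sum A_s'\otimes A_s''$ with the $A_s''$ linearly independent, and apply this fact in each variable in turn. For the last claim, consider the lowest term in the difference of two candidates.
\end{proof}

After scaling, our pdes will take the form
\begin{equation}\label{spde}
\hbar\,\sS(\xi_k)\pd_{\xi_k}G=\sQ(u_k,\xi_k,\hbar)\pd_kG-\frac\hbar\theta\sum_l\sP_{kl}\pd_k\pd_lG,\qquad\hbar=\ep^3 .
\end{equation}
Here $\xi_1=\xi_1^0-s_1\ep^2x$ and $\xi_2=\xi_2^0+s_2\ep^2y$, with constants $\xi_1^0<\xi_2^0$ and $s_k>0$. The $\sP_{kl}$ are formed with $\xi$ in place of $c$, and $\sQ,\sR$ have degree at most two in $u$.

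\begin{lemma}\label{le:conn}
Let $J_1,J_2$ be half-lines with a common endpoint $u_*$, where $\sR(u_*)=0$. Suppose that $\sQ(\cdot,\xi_k^0,0)$ has degree two and no zero in $\overline{J_k}$. Then
\[
G(u_*,u_*)\simeq\cR(\ep)\,G(\infty,\infty),
\]
where $\infty$ denotes the infinite end of $J_k$. The series $\cR\in1+\fA_+$ depends only on the equation, and is the same for both signs of $\ep$. If $G(\infty,\infty)\to\sF$ for all ranks, then $\cR$ is obtained by integrating $\pd_kG=\cA_kG$ along the ray $|u_1-u_*|=|u_2-u_*|$, where $\cA_k(u)\in\fA_+$ is determined recursively by
\begin{equation}\label{Ak}
\sQ\,\cA_k=\hbar\,\sS\,\pd_{\xi_k}+\frac\hbar\theta\sum_l\sP_{kl}\big(\pd_l\cA_k+\cA_k\cA_l\big).
\end{equation}
If $i=\infty$, the variables $u_1,\xi_1$ and the hypotheses on them may be omitted.
\end{lemma}

\begin{proof}
Put $t_k=(1+|u_k-u_*|)^{-1}$. In this proof $\pd_k$ means $\pd/\pd t_k$. Since $\pd_{u_k}=\pm t_k^2\pd_k$, and $t_k^2\sQ$ has no zero on $[0,1]$, the system becomes
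\[
\pd_kG=\hbar\,\mathsf a_k\pd_{\xi_k}G+\hbar\sum_l\mathsf b_{kl}\pd_l\pd_kG .
\]
The coefficients are smooth on the closed square $[0,1]^2$ for $(\xi,\hbar)$ near $(\xi^0,0)$. Each $\mathsf b_{kl}$ is a smooth multiple of $t_k^2t_l^2\sP_{kl}$, so it vanishes at the corners $(0,0)$ and $(1,1)$. In these coordinates \eqref{Ak} reads
$\cA_k=\hbar\mathsf a_k\pd_{\xi_k}+\hbar\sum_l\mathsf b_{kl}(\pd_l\cA_k+\cA_k\cA_l)$.
As $\hbar\pd_{\xi_k}$ has degree one, there is a unique solution in $\fA_+$, and it is smooth on the closed square. Truncate it at degree $K$ and put $E_k=\pd_kG-\cA_kG$. Then
\begin{equation}\label{Ek}
E_k=\hbar\sum_l\mathsf b_{kl}\big(\cA_kE_l+\pd_lE_k\big)+\mathcal B_kG,
\end{equation}
where $\mathcal B_k$ consists of terms and Taylor remainders of degree at least $K$.

Each of the two conditions defining $G$ is monotone in its $t_k$. Passing to complements, we write $G$ as a signed sum of at most four solutions that take values in $[0,1]$ and are nondecreasing in both $t_k$. So we may assume that $G$ has these properties. Substitute
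\[
t_k=\tau+\tau(1-\tau)v_k,\qquad 0<\tau<1,\quad |v_k|<\tfrac12 .
\]
Since $\pd_\tau t_k\ge\frac12$, the positive measures $\pd_kG$ have mass at most $2$ per unit volume in $(v,x,y)$. Moreover
\[
\sum_l\mathsf b_{kl}\pd_l=\sum_l\frac{\mathsf b_{kl}}{\tau(1-\tau)}\,\pd_{v_l}
\]
has coefficients that are smooth up to $\tau=0,1$.

Test $E_k$ against functions of compact support in $(\tau,v)$ which, with their $v$-derivatives, are uniformly admissible. The mass bound gives the estimate $O(n^{C+1})$. Each use of \eqref{Ek}, followed by integration by parts in $v,x,y$, gains a factor $\hbar$ up to powers of $\log n$, at the cost of an error $O(n^{C+1-K/30})$. After $K$ uses we find that $E_k$ tests to $O(n^{C+1-K/30})$. No $\tau$-derivative of the test function is involved, so the cutoff in $\tau$ can be removed.

Let $\cU(\tau,v)\in1+\fA_+$ solve $\pd_\tau\cU=-\cU\sum_k(\pd_\tau t_k)\cA_k$ with $\cU(1,v)=1$. Up to terms of degree at least $K$, we have $\pd_\tau(\cU G)=\cU\sum_k(\pd_\tau t_k)E_k$. Integrate over $\tau$, and over $v$ against a smooth probability density $\chi$ of compact support. This proves the claim with $\cR=\int\cU(0,v)\chi(v)\,dv$. If $G(\infty,\infty)\to\sF$, then $\cR$ does not depend on $\chi$ by Lemma \ref{le:uniq}, so $\cR=\cU(0,0)$.
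\end{proof}

\subsection{From weak to uniform expansions}\label{ss:unif}

Let $w=e^{-\theta nV}$ on a closed interval $I$, with $V$ continuous, and with $\liminf_{|x|\to\infty}V(x)/\log x^2>1$ if $I$ is unbounded. We call $V$ \emph{regular} if the following hold. Its equilibrium measure $\mu$ is supported on one interval $[A,B]$ interior to $I$. The function $V$ is smooth near $[A,B]$, and $\mu$ has density
\[
\rho(x)=\tfrac1{2\pi}S(x)\sqrt{(x-A)(B-x)},\qquad S>0\ \text{ on }[A,B].
\]
Finally, the effective potential $V(x)-2\int\log|x-y|\,d\mu(y)$ attains its minimum only on $[A,B]$.

We use two standard facts \cite{BG1,BG2,MM}. With probability $1-O(n^{-M})$ for every $M$,
\begin{itemize}
\item[(C1)] all eigenvalues lie in any prescribed neighbourhood of $[A,B]$;
\item[(C2)] $\cL=\sum_m\delta_{\lambda_m}-n\mu$ satisfies $|\cL f|\le n^{2/3}\|f'\|_\infty$ for all Lipschitz $f$.
\end{itemize}
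For compact $I$ the constants depend only on bounds for $V'$ and $\rho$, and on the excess of the effective potential outside the neighbourhood. So they are uniform in compact smooth families. For the Gaussian and Laguerre ensembles scaled to $[-2,2]$, both facts also follow from the tridiagonal models \cite{DE}, uniformly in the Laguerre parameter $p\ge n$. There the entries lie within $O(n^{-1/2}\log n)$ of a slowly varying profile. Gershgorin's theorem gives (C1), and cutting into nearly Toeplitz blocks of length $\sqrt n$ gives (C2).

In the next two lemmas the support is $[-2,2]$, and $P_n(x,y)$ is $\Prob(n,a,b)$ in affine coordinates of scale $\asymp n^{-2/3}$, centred within $O(1/n)$ of the edges. If $i=\infty$, no regularity at the left edge is needed.

\begin{lemma}\label{le:smooth}
For $|x|,|y|\le C\log n$ we have $|\pd^\alpha P_n|\le C_\alpha n^{13|\alpha|/48}$.
\end{lemma}

\begin{proof}
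Let $\ell=n^{-1/8}$. On the event (C2), for every $s\ge\ell$ at most $Cns^{3/2}$ eigenvalues lie within $s$ of an edge. Let $v$ be a bounded linear combination of two bump functions of scale $\ell$, each equal to $1$ within $\ell$ of its edge and to $0$ beyond $2\ell$. Square brackets will denote divided differences. The change of variables $\lambda\mapsto\lambda+tv(\lambda)$ gives
\[
\Prob\big(n,a+tv(-2),b+tv(2)\big)=\E\big[1_{\{\lambda_i>a,\,\lambda_{n+1-j}<b\}}\,e^{\Psi(t)}\big],\qquad \E e^{\Psi(t)}=1,
\]
where
\begin{align*}
\Psi(t)={}&\beta\sum_{m<m'}\log\big(1+tv[\lambda_m,\lambda_{m'}]\big)+\sum_m\log\big(1+tv'(\lambda_m)\big)\\
&-\theta n\sum_m\big(V(\lambda_m+tv(\lambda_m))-V(\lambda_m)\big).
\end{align*}
We have $|v[\lambda,\lambda']|\le C/\max(\ell,|\lambda-\lambda'|)$, and $v[\lambda,\lambda']$ vanishes unless one argument is within $2\ell$ of an edge. So, on (C2) and for $r\ge2$,
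\[
|\Psi^{(r)}(0)|\le C\,n\ell^{3/2}\cdot n\ell^{3/2-r}+Cn^2\ell^{3/2}\le C(n\sqrt\ell)^r .
\]
Off this event all derivatives of $\Psi$ at $0$ are polynomially bounded.

Put $N=\Psi'(0)/(n\sqrt\ell)$. Differentiating $\E e^{\Psi}=1$ an even number $r$ of times gives $\E N^r\le C\sum_{s<r}\E|N|^s$. Hence all moments of $N$ are bounded. So all directional derivatives of $\Prob$ of order $r$ are $O((n\sqrt\ell)^r)$, and by polarization so are the mixed ones. Finally $n^{-2/3}\cdot n\sqrt\ell=n^{13/48}$.
\end{proof}

\begin{lemma}\label{le:up}
Suppose that $P_n\simeq\cD\sF$ for all ranks, where $\cD=\sum\ep^rD_r\in1+\fA_+$. Then each $F_j'$ is a Schwartz function, and $P_n=\cD^{<K}\sF+O(\ep^K)$ uniformly on $\R^2$ for every $K$.
\end{lemma}

\begin{proof}
Let $\varphi\in C_c^\infty(\R^2)$ have integral one and vanishing moments of orders $1,\dots,L$, and put $\varphi_n=n^{3/5}\varphi(n^{3/10}\,\cdot)$. Its derivatives, translated to any point of the box $|x|,|y|\le\log n$, are admissible.

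Fix $\alpha$ and let $Q=(\cD^{-1})^{<K}P_n$. Since $\frac3{10}-\frac{13}{48}>\frac1{40}$, Lemma \ref{le:smooth} and Taylor's formula give $\pd^\alpha Q*(\varphi_n-\varphi_{2n})=O(n^{1+|\alpha|-L/40})$ on the box. Now $\sF\simeq\cD^{-1}P_n$. Choosing $L$ and then $K$ large, we get $\pd^\alpha\sF*(\varphi_n-\varphi_{2n})=O(1/n)$ on the box. Summing over $n,2n,4n,\dots$ shows that $\pd^\alpha\sF$ is continuous and $O(n^{|\alpha|})$ there. Thus the derivatives of $F_j$ grow at most exponentially. Interpolation with \eqref{tails} on unit intervals shows that $F_j'$ is Schwartz.

In the same way, for any $M$ and for $L,K$ large, on the box and up to errors $O(n^{-M})$,
\[
P_n=P_n*\varphi_n=(\cD^{<K}\sF)*\varphi_n=\cD^{<K}\sF .
\]
The case $i=j=\infty$ gives $D_r1=0$ for $r\ge1$. The case $i=\infty$ gives $\pd_xD_rF_j(y)=0$. By Lemma \ref{le:uniq}, the terms of $D_r$ free of $\pd_x$ therefore do not involve $x$, and the same holds for $y$. So each $D_r\sF$ is bounded, and it changes by $O(n^{-M})$ when $(x,y)$ is moved to the nearest point of the box. The same is true of $P_n$, by monotonicity and the expansions of its marginals at $\pm\log n$. Discarding the surplus terms proves the claim for every $K$.
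\end{proof}

\section{Studies of Gaussian $\beta$-ensembles}

In this section $w(x)=e^{-\theta x^2/2}$. Here and in Section 5 we use the notation
\[
n'=n+\tfrac12-\tfrac1\beta,\qquad \nu=\tfrac12+\tfrac1\beta .
\]
The shift $n'$ is familiar from \cite{B2,FT,JM}. Let $T_n$ be the Jacobi matrix with independent diagonal entries $N(0,1/\theta)$ and off-diagonal entries $\chi_{\beta(n-1)}/\sqrt\beta,\dots,\chi_\beta/\sqrt\beta$. By \cite{DE}, its eigenvalues form our ensemble, and its spectral weights at $e_1$ are independent of them and distributed as $g_m/\sum g_{m'}$.

It follows that the zeros of $U$ are distributed as the spectrum of $T_{n-1}$. Also $\sum g_m$ is distributed as $\chi^2_{\beta n}/\beta$. So, with $g_*\sim N(0,1/\theta)$, the roots of $U(z)+g_*-z=u$ are distributed as the spectrum of $T_{n+1}-ue_1e_1^T$, jointly in $u$.

\subsection{Derivation of the partial differential equations}

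Take first $W=U$ and $Z_c=Z[\frac1{c-\lambda}]+Z_0$. By \eqref{Z},
\begin{align*}
\theta^{-1}\Div Z_c&=U'(c)+U(c)^2-\sum_m\frac{g_m\lambda_m}{c-\lambda_m}+n-\sum_m g_m\\
&=U'(c)+U(c)^2-cU(c)+n .
\end{align*}
Next take $W=U+g_*-z$, and add $(c-g_*-2U(c))\pd_{g_*}$ to $Z_c$. Then
\begin{align*}
Z_cW(z)&=-W(z)+\frac{(W(c)-W(z))^2}{c-z},\\
\Div Z_c&=\theta\big[W'(c)+W(c)^2+cW(c)+n+1\big]-1 .
\end{align*}
Label these two cases $\vs=1$ and $\vs=-1$. Lemma \ref{le:pde} applies to both, with
\begin{equation}\label{Gdata}
\sS=1,\qquad \sR=\vs u,\qquad \sQ=u^2-\vs cu+n'-\vs\nu .
\end{equation}
The case $\vs=-1$, with $n-1$ poles and $u_k=-w_k$, reads as follows.

\begin{theorem}\label{th:Gpde}
For $\beta>0$ and $n\ge2$, the function
\[
G=\mathbb P\big(\lambda_{\min}(T_n+w_1e_1e_1^T)>a,\ \lambda_{\max}(T_n+w_2e_1e_1^T)<b\big)
\]
equals $\Prob(n,a,b)$ at $w_1=w_2=0$. As a distribution on $a<b$, $(w_1,w_2)\in\R^2$, it satisfies
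\[
\pd_bG+(w_2^2-bw_2+n)\pd_{w_2}G+\frac2\beta\Big[w_2\pd_{w_2}^2+\Big(w_1+\frac{(w_2-w_1)^2}{b-a}\Big)\pd_{w_1}\pd_{w_2}\Big]G=0,
\]
together with the equation obtained by exchanging $(a,w_1)$ and $(b,w_2)$.
\end{theorem}

\subsection{Evolution in $n$}

Put $\ep=n'^{-1/3}$ and
\[
P_n(x,y)=\Prob\big(n,\,-2\sqrt{n'}-n'^{-1/6}x,\ 2\sqrt{n'}+n'^{-1/6}y\big).
\]
We first note that
\begin{equation}\label{lead}
P_n\to\sF\quad\text{weakly}.
\end{equation}
Indeed, $-T_n$ is conjugate to $T_n$ with its diagonal negated. In \cite[Sections 5 and 6]{RRV}, the rescaled partial sums of the diagonal and of the off-diagonal entries converge to $\sqrt{2/\beta}\,b_1(x)$ and $x^2/2+\sqrt{2/\beta}\,b_2(x)$, with independent Brownian motions $b_1,b_2$. The convergence of the eigenvalues is then proved pathwise, after a Skorokhod embedding. So it applies to $T_n$ and $-T_n$ simultaneously. The two limiting operators are driven by $(b_2\pm b_1)/\sqrt2$, which are independent.

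In \eqref{Gdata}, put $c=\sqrt{n'}\,\xi$ and replace $u$ by $\vs\sqrt{n'}\,u$. Both systems become \eqref{spde}, with
\[
\hbar=\vs\ep^3,\quad \sS=1,\quad\sR=u,\quad\sQ=u^2-\xi u+1-\nu\hbar,\quad \xi_1=-2-\ep^2x,\quad\xi_2=2+\ep^2y .
\]
Take $J_1=(0,\infty)$ and $J_2=(-\infty,0)$, which avoid the double roots $-1$ and $1$ respectively. At infinity $G$ is $\Prob(n,a,b)$. By interlacing, at the origin it is $\Prob(n-\vs,a,b)$, with the same ranks. Passing to the coordinates of $P_{n-\vs}$ is the substitution
\begin{equation}\label{resc}
\xi_2\mapsto2(1-\hbar)^{1/2}+(1-\hbar)^{-1/6}(\xi_2-2)=\xi_2-\hbar+\tfrac\hbar6(\xi_2-2)+O(\hbar^2),
\end{equation}
and symmetrically for $\xi_1$. We absorb it into the series of Lemma \ref{le:conn}, and obtain a single series $\cR=\sum\ep^rR_r$ with
\begin{equation}\label{rec}
P_{n-1}\simeq\cR(\ep)P_n,\qquad P_{n+1}\simeq\cR(-\ep)P_n .
\end{equation}

\begin{lemma}\label{le:R}
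We have $\cR\in1+\ep^3\fA_+$, and
\[
R_5=\tfrac1{30}(x^2\pd_x+y^2\pd_y)-\tfrac1{20\theta}(\pd_x^2+\pd_y^2)-\tfrac1{6\theta}\pd_x\pd_y .
\]
\end{lemma}

\begin{proof}
Let $q_k=u_k^2-\xi_ku_k+1$. By \eqref{Ak}, $\cA_k-\hbar q_k^{-1}\pd_{\xi_k}$ lies in the ideal $\ep^3\fA_+$. Modulo degree six, for some functions $f_k$,
\[
\cA_k=\frac\hbar{q_k}\pd_{\xi_k}+\hbar^2f_k(u)\pd_{\xi_k}+\frac{\hbar^3}\theta\sum_l\frac{\sP_{kl}}{q_k^2q_l}\Big|_{\xi=(-2,2)}\pd_{\xi_k}\pd_{\xi_l}.
\]
We integrate along $u=(s,-s)$, from $s=\infty$ to $s=0$. The first term alone yields the substitution
\[
\xi_2\mapsto\xi_2+\hbar\int_0^\infty\frac{ds}{(1+s)^2+(\xi_2-2)s}+O(\hbar^2),
\]
in which the integral equals $1-\frac16(\xi_2-2)+\frac1{30}(\xi_2-2)^2-\cdots$. Its first two terms cancel against \eqref{resc}. What remains is $y\mapsto y+\mathrm{const}\cdot\ep^4+\frac1{30}\ep^5y^2+O(\ep^6)$, and likewise for $x$. This substitution lies in $1+\ep^3\fA_+$, which proves the first claim.

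The other two terms of $\cA_k$ have degrees four and five, with coefficients constant in $x,y$. Their commutators with the first term have degree at least seven, so they simply add their integrals. On the path we have $q_k=(1+s)^2$, $\sP_{11}=-\sP_{22}=s$ and $\sP_{21}=-\sP_{12}=s(1+s)$. The contribution of degree five is thus
\[
\frac{\hbar^3}\theta\int_0^\infty\frac{-s(\pd_{\xi_1}^2+\pd_{\xi_2}^2)+2s(1+s)\pd_{\xi_1}\pd_{\xi_2}}{(1+s)^6}\,ds
=-\frac{\ep^5}\theta\Big(\frac{\pd_x^2+\pd_y^2}{20}+\frac{\pd_x\pd_y}6\Big).\qedhere
\]
\end{proof}

\subsection{Asymptotic independence to all orders}

\begin{theorem}\label{th:G}
Let $\beta>0$. There are differential operators $D_{2r}$ with polynomial coefficients, of order at most $2r$ and independent of the ranks, such that for every $K$, uniformly on $\R^2$,
\[
P_n(x,y)=\sum_{r=0}^{K-1}n'^{-2r/3}D_{2r}\big[F_i(x)F_j(y)\big]+O(n^{-2K/3}).
\]
Here $D_0=1$ and
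\[
D_2=\frac1{20}(x^2\pd_x+y^2\pd_y)-\frac3{20\beta}(\pd_x^2+\pd_y^2)-\frac1{2\beta}\pd_x\pd_y .
\]
\end{theorem}

\begin{proof}
Consider the formal equation
\begin{equation}\label{formal}
\cD\big(\ep(1-\ep^3)^{-1/3}\big)=\cR(\ep)\cD(\ep),\qquad \cD=\sum\ep^rD_r,\quad D_0=1 .
\end{equation}
By Lemma \ref{le:R}, its coefficient of $\ep^{r+3}$ has the form $\frac r3D_r=\sum_{s<r}(R_{r+3-s}+\mathrm{const})D_s$, where $R_{r+3-s}$ has order at most $r-s$. So there is a unique solution, and it lies in $1+\fA_+$.

Truncate $\cD^{-1}$ at a large degree, and let $Q_m=\cD^{-1}(m'^{-1/3})P_m$. By \eqref{rec} and \eqref{formal}, $Q_m-Q_{m-1}$ is $O(m^{-M-1})$ on admissible functions. A function admissible at level $n$ is admissible at every level $m\ge n$, with the same constants. Summing over $m>n$ and using \eqref{lead} gives $\sF\simeq\cD^{-1}P_n$. Hence $P_n\simeq\cD\sF$, and Lemma \ref{le:up} makes the expansion uniform.

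The second relation in \eqref{rec} and Lemma \ref{le:uniq} now give $\cD(\ep(1+\ep^3)^{-1/3})=\cR(-\ep)\cD(\ep)$. This says that $\cD(-\ep)$ also solves \eqref{formal}. By uniqueness $\cD$ is even. The coefficient of $\ep^5$ in \eqref{formal} then gives $D_2=\frac32R_5$.
\end{proof}

\section{Studies of one-cut $\beta$-ensembles}

Let $w=e^{-\theta nV}$, with $V$ regular as in Section \ref{ss:unif}. Define $\rho_\pm$ and $r_\pm$ by writing $\rho(B-s)$ and $\rho(A+s)$, respectively, as $\pi^{-1}\rho_\pm\sqrt s\,(1-r_\pm s+O(s^2))$. Put
\[
\sigma_\pm=(n\rho_\pm)^{-2/3},\qquad h_\pm=\frac{\sigma_\pm}{B-A},\qquad\kappa_\pm=\frac25r_\pm\sigma_\pm,
\]
and
\begin{equation}\label{D}
\mathsf D=\kappa_-x^2\pd_x+\kappa_+y^2\pd_y-\frac{h_-+\kappa_-}{2\beta}\pd_x^2-\frac{h_++\kappa_+}{2\beta}\pd_y^2-\frac2\beta\sqrt{h_-h_+}\,\pd_x\pd_y .
\end{equation}

\begin{theorem}\label{th:V}
Let $\beta>0$ and let $V$ be regular. There are constants $m_\pm$, and differential operators $D_r$ with polynomial coefficients and of order at most $r$, all independent of the ranks, such that for every $K\ge3$, uniformly on $\R^2$,
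\begin{multline*}
\Prob\Big(n,\ A+\frac{m_-}n-\sigma_-x,\ B+\frac{m_+}n+\sigma_+y\Big)\\
=\Big(1+\mathsf D+\sum_{r=3}^{K-1}n^{-r/3}D_r\Big)\big[F_i(x)F_j(y)\big]+O(n^{-K/3}).
\end{multline*}
In a compact smooth family of regular potentials on a compact interval, the coefficients vary smoothly and the estimate is uniform.
\end{theorem}

Subtracting the product of the two marginals gives \eqref{indep}. For $\beta=2$, the one-edge part of \eqref{D} agrees with the formula found in \cite{LMZ}.

\begin{proof}
We may assume that $[A,B]=[-2,2]$. By (C1) we may also take $I$ to be a small compact neighbourhood of this interval. For $0\le t\le1$ the potentials $V_t=(1-t)x^2/2+tV$ are regular, with the same support and with $S_t=1-t+tS$. We suppress $t$ and denote $t$-derivatives by a dot. Let
\[
\Xi\psi(x)=V'(x)\psi(x)-2\int\psi[x,y]\,d\mu(y).
\]
On smooth functions near $[-2,2]$, and modulo constants, Tricomi's formula gives the right inverse (cf.\ \cite{BFG})
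\[
\Xi^{-1}f(x)=\frac1{S(x)}\int_{-2}^2\frac{f[x,y]\,dy}{\pi\sqrt{4-y^2}} .
\]
The vector field $\sum\psi(\lambda_m)\pd_{\lambda_m}$ has divergence
\begin{equation}\label{loop}
-\theta n\,\cL(\Xi\psi)+\theta\,\cL^{2}\psi[\cdot,\cdot]+(1-\theta)(n\mu+\cL)\psi',
\end{equation}
where $\cL^r$ is the $r$th tensor power. It sends the indicator $H$ of $\{\lambda_i>c_1,\ \lambda_{n+1-j}<c_2\}$ to $-\sum_k\psi(c_k)\pd_{c_k}H$. We cut off all vector fields near $\pd I$. By (C1) the resulting errors are $O(n^{-M})$ for every $M$, and we omit them. Put $\ep=n^{-1/3}$, $c_1=-2-\sigma_-x$, $c_2=2+\sigma_+y$, $\xi^0=(-2,2)$ and $P=\E H$.

\medskip\noindent\emph{Step 1: linear statistics act as differential operators.}
Let $f$ be smooth in $r\ge1$ variables, and let $\psi=\Xi^{-1}f$, with $\Xi^{-1}$ acting on the first variable. Integration by parts along the field $\sum_m\cL^{r-1}\psi(\lambda_m,\cdot)\,\pd_{\lambda_m}$ gives
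\begin{equation}\label{hier}
\begin{aligned}
\theta\,\E[H\cL^rf]={}&-\frac1n\sum_k\E\big[\pd_{c_k}H\;\cL^{r-1}\psi(c_k,\cdot)\big]+\E\big[H(\cL^{r-1}f_1+\cL^{r-2}f_2)\big]\\
&+\frac1n\,\E\big[H(\cL^{r-1}f_3+\cL^rf_4+\cL^{r+1}f_5)\big].
\end{aligned}
\end{equation}
The functions $f_1,\dots,f_5$ are smooth and independent of $n$. Here $f_1,f_4,f_5$ come from \eqref{loop}. The terms $f_2,f_3$ come from differentiating the factors $\cL$, and are absent if $r=1$. We expand $\psi(c_k,\cdot)$ about $\xi_k^0$ by Taylor's formula.

Consider a term $\ep^sQ\,\E[H\cL^rf]$, where $Q$ has polynomial coefficients and order $d\le s$. On (C2) we have $|\cL^rf|\le C\ep^{-2r}$. So this term is $O(n^{C+1}\ep^{s-d-2r})$ on admissible functions. Since $n^{-1}\pd_{c_k}$ has degree one, substituting \eqref{hier} preserves $d\le s$ and raises $s-d-2r$ by at least one in every resulting term. After finitely many substitutions, only terms with $r=0$ are not negligible. Thus $\E[H\cL^rf]\simeq\cA_fP$ for some $\cA_f\in\fA$, whose term of degree zero is a constant. Subtracting $P$ times the case $H=1$, we see that $\Cov(H,\cL^rf)$ is given by an element of $\fA_+$ applied to $P$.

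Modulo degree three, \eqref{hier} shows that for $r=1$ this element is $\ep$ times a constant vector field. For $r=2$ it is such a term plus
\begin{equation}\label{two}
\frac1{\theta^2n^2}\sum_{k,l}\big((\Xi^{-1}\otimes\Xi^{-1})f\big)(\xi_k^0,\xi_l^0)\,\pd_{c_k}\pd_{c_l}.
\end{equation}

\medskip\noindent\emph{Step 2: evolution in $t$.}
From now on let $\psi=-\Xi^{-1}\dot V$. At fixed $c$ we have $\pd_t\E H=-\theta n\Cov(H,\cL\dot V)$. So at fixed $x,y$, by \eqref{loop},
\begin{equation}\label{flow}
\dot P=\sum_k\big(\dot c_k-\psi(c_k)\big)\pd_{c_k}P+\Cov\big(H,\ \theta\cL^2\psi[\cdot,\cdot]+(1-\theta)\cL\psi'\big).
\end{equation}
On the support, $\Xi\psi(x)=2\,\mathrm{p.v.}\!\int\frac{\psi(y)\rho(y)}{x-y}dy$ and $\dot V(x)=2\int\log|x-y|\,\dot\rho(y)\,dy+\mathrm{const}$. A bounded function whose finite Hilbert transform is constant must vanish. Hence $\psi\rho=-\int_{-2}^x\dot\rho$, that is, $\psi$ transports $\mu_t$. In particular $\psi(\pm2)=0$.

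For $y<0$, the mass of $n\mu$ to the right of $c_2$ is $\frac2{3\pi}|y+\kappa_+y^2+\cdots|^{3/2}$. It is conserved by the flow of $\psi$, so
\begin{equation}\label{dots}
\dot\sigma_+=\psi'(2)\sigma_+,\qquad\dot\kappa_+=-\tfrac12\psi''(2)\sigma_+,
\end{equation}
and symmetrically at $-2$. The first sum in \eqref{flow} is therefore $(\dot\kappa_-x^2\pd_x+\dot\kappa_+y^2\pd_y)P$ plus terms of degree at least four.

By Step 1, $\dot P\simeq\mathcal G_tP$ with $\mathcal G_t\in\fA_+$, uniformly in $t$. Solve $\dot{\cU}=-\cU\mathcal G_t$ with $\cU|_{t=1}=1$, and integrate $\pd_t(\cU P)$ over $[0,1]$. This gives $P|_{t=1}\simeq(\cU P)|_{t=0}$. Theorem \ref{th:G} then yields $P|_{t=1}\simeq\cD\sF$ with $\cD\in1+\fA_+$.

\medskip\noindent\emph{Step 3: the first correction.}
For every smooth $\psi$,
\[
\big((\Xi^{-1}\otimes\Xi^{-1})\psi[\cdot,\cdot]\big)(\xi,\xi')=\frac{\psi[\xi,\xi',2,-2]}{S(\xi)S(\xi')} .
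\]
This is immediate for $\psi(x)=1/(z-x)$, and follows in general by linearity and density. For our $\psi$,
\[
\psi[2,2,2,-2]=\frac{\psi''(2)}8-\frac{\psi'(2)}{16},\qquad\psi[2,2,-2,-2]=\frac{\psi'(2)+\psi'(-2)}{16}.
\]
Insert these into \eqref{two} and \eqref{flow}, using $(nS(\pm2))^{-2}=\sigma_\pm^3$ and \eqref{dots}. The coefficient of $\pd_y^2$ is $-\frac1{4\theta}(\dot\kappa_++\dot h_+)$, and that of $\pd_x\pd_y$ is $-\frac1\theta\frac d{dt}\sqrt{h_-h_+}$. So the part of $\mathcal G_t$ of degree two is $\dot{\mathsf D}$.

The parts of degree one are constant vector fields, and they commute. At $t=0$, formula \eqref{D} is $n^{-2/3}D_2$ with $D_2$ as in Theorem \ref{th:G}. Replacing $n'$ by $n$ in that theorem is, modulo degree three, a translation of order $\ep$. Hence, modulo degree three, $\cD$ is $1+\mathsf D$ followed by a translation of order $\ep$. We choose $m_\pm$ to remove the translation, and apply Lemma \ref{le:up}. Every step depends smoothly and uniformly on parameters.
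\end{proof}

\section{Studies of Laguerre $\beta$-ensembles}

Now let $w(x)=x^{\theta\alpha}e^{-\theta x}$ on $(0,\infty)$, where $\alpha=p-n+1-1/\theta$ and $p>n-1$ is real. Put $p'=p+\frac12-\frac1\beta$. For $p>n$, let $g_0$ have density proportional to $g^{\theta(p-n)-1}e^{-\theta g}$. We use the following consequences of the Dixon--Anderson integral (see \cite{FR} and \cite[Chapter 4]{For}). The roots of each equation below form a Laguerre ensemble with the parameters shown:
\begin{equation}\label{DA}
\begin{aligned}
U(z)=0:&\quad(n-1,p),&\qquad U(z)+g_0/z=1:&\quad(n+1,p),\\
U(z)=1:&\quad(n,p+1),&\qquad U(z)+g_0/z=0:&\quad(n,p-1).
\end{aligned}
\end{equation}

\subsection{Derivation of the partial differential equations}

\begin{theorem}\label{th:Lpde}
For $W=U$, the function $G$ satisfies \eqref{pde} with
\[
\sS=c,\qquad\sR=u(1-u),\qquad\sQ=(n'-\nu)(1-u)+(p'+\nu)u-cu(1-u).
\]
For $p>n$ and $W=U+g_0/z$, it satisfies the same system with $n'$ and $p'$ exchanged.
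\end{theorem}

\begin{proof}
Take $Z_c=Z[e]+Z_0$ with $e=\frac\lambda{c-\lambda}=\frac c{c-\lambda}-1$. The first hypothesis of Lemma \ref{le:pde} follows from \eqref{Z}. Also $Z[e]\sum\log\lambda_m=U(c)$ and $Z[e]\sum\lambda_m=cU(c)-\sum g_m$. Hence
\[
\theta^{-1}\Div Z_c=cU'(c)+cU(c)^2-(c-\alpha)U(c)+n,
\]
which is the second hypothesis.

For the other case, use the same field on $n+1$ poles, the additional one being $\lambda_0=0$ with weight $g_0$. The field fixes $\lambda_0$, since $e(0)=0$. With respect to $\prod_{m\ge1}d\lambda_m\prod_{m\ge0}d\log g_m$, the density is the $\theta$th power of
\[
\Delta(\lambda_0,\dots,\lambda_n)^2\prod_{m\ge0}g_me^{-g_m}\cdot g_0^{p-n-1}\prod_{m\ge1}\lambda_m^{p-n-1-1/\theta}e^{-\lambda_m}.
\]
Write $W=W(c)$ and $u_0=g_0/c$. The divergence of $Z[e]$ for the reference measure is now $-u_0$. Moreover $Z[e]\log g_0=u_0-2W$ and $Z[e]\sum_{m\ge1}\log\lambda_m=W-u_0$. The terms in $u_0$ cancel, leaving
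\[
\theta^{-1}\Div Z_c=cW'(c)+cW^2-cW+(n-p+1-1/\theta)W+p .\qedhere
\]
\end{proof}

\subsection{Scaling of the pdes}

Put $\ep=n'^{-1/3}$, $\gamma=\sqrt{n'/p'}$ and $\sigma_\pm=(\sqrt{p'}\pm\sqrt{n'})^{4/3}(n'p')^{-1/6}$, and let
\[
P_{n,p}(x,y)=\Prob\big(n,\ (\sqrt{p'}-\sqrt{n'})^2-\sigma_-x,\ (\sqrt{p'}+\sqrt{n'})^2+\sigma_+y\big).
\]

\begin{theorem}\label{th:L}
Let $\beta>0$ and $\delta>0$. Then $P_{n,p}$ has an expansion of the form in Theorem \ref{th:G}, with operators $D_{2r}$ depending smoothly on $\gamma$. It is uniform on $\R^2$ and in $p\ge(1+\delta)n$. If $i=\infty$, it is uniform in all $p\ge n$. The term $n'^{-2/3}D_2$ is given by \eqref{D} with
\[
h_\pm=\frac14\Big(\frac1{\sqrt{n'}}\pm\frac1{\sqrt{p'}}\Big)^{4/3},\qquad\kappa_\pm=\frac{h_\pm}5\Big(1\mp\frac{8\gamma}{(1\pm\gamma)^2}\Big).
\]
\end{theorem}

\begin{proof}
\emph{Existence.} Let $\tilde p=n+\alpha$ and $\tilde\gamma=\sqrt{n/\tilde p}$. The substitution $\lambda=n+\tilde p+\sqrt{n\tilde p}\,x$ leads to a potential with
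\[
V'(x)=\frac{x+2\tilde\gamma}{1+\tilde\gamma x+\tilde\gamma^2},\qquad [A,B]=[-2,2],\qquad S(x)=\frac1{1+\tilde\gamma x+\tilde\gamma^2}.
\]
It is regular near $[-2,2]$ and smooth in $\tilde\gamma\in[0,1)$. By (C1), Theorem \ref{th:V} applies uniformly in $p\ge(1+\delta)n$. Since $n+\tilde p=n'+p'$, the change to our present coordinates acts as an element of $1+\fA_+$ that is smooth in $\gamma\in[0,1)$. So $P_{n,p}\simeq\cD(\ep,\gamma)\sF$. Modulo degree three, $\cD$ is $1+\mathsf D$ followed by a translation of order $\ep$. We show next that $\cD$ is even in $\ep$, which also excludes the translation.

\medskip\noindent\emph{Parity.} Let $0<\gamma<1$. Label the two systems of Theorem \ref{th:Lpde} by $\vs=1$ and $\vs=-1$. Put $c=n'\xi$, and replace $u$ by $1-u$ in the second system. Both become \eqref{spde}, with
\[
\hbar=\vs\ep^3,\qquad\sQ=(1-\nu\hbar)(1-u)+(\gamma^{-2}+\nu\hbar)u-\xi u(1-u).
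\]
At $\hbar=0$ and $\xi=(1\mp1/\gamma)^2$, this polynomial is $(1-(1\mp1/\gamma)u)^2$. Its double root is negative at the left edge and lies in $(0,1)$ at the right edge. So Lemma \ref{le:conn} applies with
\[
u_*=0,\ \ J_1=(0,\infty),\ \ J_2=(-\infty,0),\qquad\text{and with}\qquad u_*=1,\ \ J_1=J_2=(1,\infty).
\]
By \eqref{DA} and interlacing, $G(0,0)$ and $G(1,1)$ are the probabilities for the parameters $(n-\vs,p)$ and $(n,p+\vs)$, with the same ranks. As in \eqref{resc}, the changes of coordinates depend on $\vs$ only through $\hbar$. By Lemma \ref{le:uniq}, both $\cD(\ep,\gamma)$ and $\cD(-\ep,\gamma)$ therefore solve the same two equations
\begin{equation}\label{Lformal}
\cD\circ\Phi_0=\cR_0\cD,\qquad\cD\circ\Phi_1=\cR_1\cD,
\end{equation}
where
\[
\Phi_0(\ep,\gamma)=\big(\ep(1-\ep^3)^{-1/3},\ \gamma(1-\ep^3)^{1/2}\big),\qquad
\Phi_1(\ep,\gamma)=\big(\ep,\ \gamma(1+\gamma^2\ep^3)^{-1/2}\big).
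\]
Thus $\cD(\ep,\gamma)^{-1}\cD(-\ep,\gamma)-1$ is invariant under both maps. Suppose that it has a lowest term $\ep^rQ(\gamma)$. Invariance under $\Phi_1$ gives $Q'=0$, and invariance under $\Phi_0$ then gives $Q=0$. Hence $\cD$ is even. Lemma \ref{le:up} completes the proof for $p\ge(1+\delta)n$.

\medskip\noindent\emph{The range $n\le p\le2n$ for $i=\infty$.} Restrict all operators to functions of $y$. The one-variable form of Lemma \ref{le:conn}, with $\vs=1$ and $u_*=1$, remains valid up to $\gamma=1$. So $P_{n,p+1}\simeq\cR_1P_{n,p}$ uniformly for $\frac12\le\gamma\le1$, with $\cR_1$ smooth on this closed interval. By \eqref{Lformal} and continuity, $\cR_1\in1+\ep^3\fA_+$.

The coefficient of $\ep^{r+3}$ in the second equation of \eqref{Lformal} then expresses $\gamma^3\pd_\gamma D_r$ through the $D_s$ with $s<r$ and their derivatives. By induction, $\cD$ extends smoothly to $\gamma=1$. It remains even and still solves that equation. So, after truncation at a large degree, $\cD^{-1}P_{n,p}$ changes by $O(n^{-M-1})$ on admissible functions when $p$ increases by one. After $n$ such steps we have $p\ge2n$, which is the range already treated. Hence $P_{n,p}\simeq\cD\sF$ uniformly for $n\le p\le 2n$, and Lemma \ref{le:up} applies.
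\end{proof}

\begin{thebibliography}{99}\small
\bibitem{AvM} M. Adler and P. van Moerbeke, Hermitian, symmetric and symplectic random ensembles: PDEs for the distribution of the spectrum, Ann. of Math. 153 (2001).
\bibitem{BCZ} E. Basor, Y. Chen and L. Zhang, PDEs satisfied by extreme eigenvalues distributions of GUE and LUE, Random Matrices Theory Appl. 1 (2012), 1150003.
\bibitem{BFG} F. Bekerman, A. Figalli and A. Guionnet, Transport maps for $\beta$-matrix models and universality, Comm. Math. Phys. 338 (2015).
\bibitem{BDN} P. Bianchi, M. Debbah and J. Najim, Asymptotic independence in the spectrum of the Gaussian unitary ensemble, arXiv:0811.0979.
\bibitem{BV} A. Bloemendal and B. Vir\'ag, Limits of spiked random matrices I, Probab. Theory Related Fields 156 (2013).
\bibitem{B1} F. Bornemann, Asymptotic independence of the extreme eigenvalues of GUE, arXiv:0902.3870.
\bibitem{B2} F. Bornemann, Asymptotic expansions of the limit laws of Gaussian and Laguerre (Wishart) ensembles at the soft edge, arXiv:2403.07628.
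\bibitem{B3} F. Bornemann, Asymptotic expansions of Gaussian and Laguerre ensembles at the soft edge III: generating functions, SIGMA 22 (2026), 047.
\bibitem{B4} F. Bornemann, Tracy--Widom calculus, noncommutative algebra, and Edgeworth expansions for unitary ensembles, preprint (2026), as cited in arXiv:2612.49432.
\bibitem{BG1} G. Borot and A. Guionnet, Asymptotic expansion of $\beta$ matrix models in the one-cut regime, Comm. Math. Phys. 317 (2013).
\bibitem{BG2} G. Borot and A. Guionnet, Asymptotic expansion of matrix models in the multi-cut regime, Forum Math. Sigma 12 (2024).
\bibitem{BEY} P. Bourgade, L. Erd\H{o}s and H.-T. Yau, Edge universality of beta ensembles, Comm. Math. Phys. 332 (2014).
\bibitem{CL} Y. Chen and S. Lyu, Gaussian unitary ensembles with jump discontinuities, PDEs and the coupled Painlev\'e IV system, arXiv:2304.04127.
\bibitem{DE} I. Dumitriu and A. Edelman, Matrix models for beta ensembles, J. Math. Phys. 43 (2002).
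\bibitem{For} P. J. Forrester, \emph{Log-Gases and Random Matrices}, Princeton University Press, 2010.
\bibitem{FRS} P. J. Forrester, A. A. Rahman and B.-J. Shen, Edge density expansions for the classical Gaussian and Laguerre ensembles, arXiv:2603.22974.
\bibitem{FR} P. J. Forrester and E. M. Rains, Interpretations of some parameter dependent generalizations of classical matrix ensembles, Probab. Theory Related Fields 131 (2005).
\bibitem{FT} P. J. Forrester and A. K. Trinh, Optimal soft edge scaling variables for the Gaussian and Laguerre even $\beta$ ensembles, Nuclear Phys. B 938 (2019).
\bibitem{HHN} W. Hachem, A. Hardy and J. Najim, Large complex correlated Wishart matrices: fluctuations and asymptotic independence at the edges, arXiv:1409.7548.
\bibitem{JM} I. M. Johnstone and Z. Ma, Fast approach to the Tracy--Widom law at the edge of GOE and GUE, arXiv:1110.0108.
\bibitem{LMZ} J. Liu, Q. Mao and L. Zhang, Edgeworth expansions of extreme eigenvalue distributions for random unitary ensembles, arXiv:2609.39169.
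\bibitem{LCX} S. Lyu, Y. Chen and S.-X. Xu, Laguerre unitary ensembles with jump discontinuities, PDEs and the coupled Painlev\'e V system, Physica D 449 (2023), 133755.
\bibitem{MM} M. Ma\"ida and \'E. Maurel-Segala, Free transport-entropy inequalities for non-convex potentials and application to concentration for random matrices, Probab. Theory Related Fields 159 (2014).
\bibitem{RRV} J. Ram\'irez, B. Rider and B. Vir\'ag, Beta ensembles, stochastic Airy spectrum, and a diffusion, J. Amer. Math. Soc. 24 (2011).
\bibitem{Rum} I. Rumanov, Beta ensembles, quantum Painlev\'e equations and isomonodromy systems, arXiv:1408.3847.
\bibitem{Shch} M. Shcherbina, Change of variables as a method to study general $\beta$-models: bulk universality, J. Math. Phys. 55 (2014).
\bibitem{TW} C. A. Tracy and H. Widom, Level-spacing distributions and the Airy kernel, Comm. Math. Phys. 159 (1994).
\end{thebibliography}

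\end{document}
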